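# The Weisfeiler–Leman dimension of finite groups is logarithmic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest Weisfeiler–Leman dimension of a group of order at most $N$ is $\Theta(\log N)$. This answers the question of Brachter and Schweitzer whether the dimension is bounded. The lower bound holds for $p$-groups of class 2 with an abelian normal subgroup of bounded index. It also holds for Hella's stronger 2-ary pebble game. We deduce that fixed-point logic with counting does not capture polynomial time on finite groups, and that strongly regular graphs have unbounded Weisfeiler–Leman dimension. The construction adapts the shifted products of Andréka, Givant and Németi.

## 1. Introduction

### The problem and earlier results

The $k$-dimensional Weisfeiler–Leman algorithm ($k$-WL) is the standard combinatorial isomorphism test. Cai, Fürer and Immerman [5] proved that no fixed $k$ suffices for graphs. Brachter and Schweitzer [3] defined three versions of $k$-WL for finite groups and showed that their dimensions are linearly related.

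We use their Version II. In it, two $k$-tuples receive the same initial colour if $g_i\mapsto h_i$ extends to an isomorphism of the subgroups they generate. The *WL dimension* of $G$ is the least $k\ge2$ such that $k$-WL distinguishes $G$ from every non-isomorphic group.

The initial colour of a generating tuple determines the group. So groups of order $N$ have WL dimension $O(\log N)$, which mirrors the $N^{\log_2N+O(1)}$ isomorphism test attributed to Tarjan [14]. Whether the dimension is bounded was asked in [3], and is called a well-known open question in [4, §7]. A positive answer would put group isomorphism in polynomial time. Grochow and Levet [7] record that it is open even whether dimension $o(\log N)$ suffices.

To my knowledge, no unbounded lower bound was known. The closest results are the following.

* Glauberman and Grabowski [6] constructed non-isomorphic groups with the same multiset of $k$-generated subgroups for $k=\Theta(\sqrt{\log N})$. Wilson [16] reached $k=\Theta(\log N)$. This invariant is determined by the initial colouring of WL.
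* Brachter and Schweitzer [3] encoded the graphs of [5] in $p$-groups, but showed that dimension 3 distinguishes the resulting groups.
* Grochow and Levet [8] proved an $\Omega(\log N)$ lower bound for the weaker *count-free* algorithm. Their examples are abelian, and ordinary WL identifies abelian groups in bounded dimension.

Grochow and Levet [7] also studied Hella's 2-ary game [11], which is at least as strong as WL. They showed that seven pebbles identify every group without nontrivial abelian normal subgroups, and left its power on general groups open. The 3-ary game trivially identifies all groups, so arity 2 is the highest at which a lower bound is possible.

### New results

We prove the lower bound directly for the 2-ary game. Let $G$ and $H$ be groups of the same finite order. A *position* is a set of at most $k$ pairs in $G\times H$, initially empty. A round has three steps.

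1. Duplicator chooses a bijection $f:G\to H$ with $f(g)=h$ for every current pair $(g,h)$.
2. Spoiler chooses $g,g'\in G$, possibly equal, and adds the pairs $(g,f(g))$ and $(g',f(g'))$.
3. Spoiler deletes pairs of his choice so that at most $k$ remain.

Spoiler wins if the position does not extend to an isomorphism between the subgroups generated by its two sides. We write $G\equiv_kH$ if Duplicator can avoid this forever.

In the $k$-pebble games of [3] (Versions I and II) and of [7], Spoiler has no more options than here, and he must announce his deletions before Duplicator moves. Hence $G\equiv_kH$ implies that Duplicator wins those games too. By the game characterisations in [3, 7, 11], the groups are then not distinguished by any of the following:

* $(k-1)$-WL;
* $k$-variable infinitary logic with counting;
* $k$-variable infinitary logic with all generalised quantifiers of arity at most 2.

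In the logics, multiplication is a ternary relation.

**Theorem 1.** *Let $p$ be a prime, $k\ge2$, and $\ell=30000k+100$. There are at least $p^{\ell^2/10}$ pairwise non-isomorphic groups of order $p^\ell$, any two of which satisfy $G\equiv_kH$. Each has nilpotency class 2, exponent $p$ (exponent 4 if $p=2$), and an elementary abelian normal subgroup of index $p^{100}$.*

This determines the worst-case dimension, up to an absolute constant, for every order. Let $D(N)$ be the largest WL dimension of a group of order $N$. Let $\mu(N)$ be the largest exponent in the prime factorisation of $N$.

**Theorem 2.** *For every $N\ge2$,*
$$\mu(N)/50000\le D(N)\le\mu(N)+1.$$
*In particular, $\max_{N'\le N}D(N')=\Theta(\log N)$.*

The next result rules out a possibility raised in [7, §1].

**Theorem 3.** *There is an isomorphism-closed class of finite groups, decidable in polynomial time from the multiplication table, that is not closed under $\equiv_k$ for any $k$. Hence fixed-point logic with counting does not capture polynomial time on finite groups.*

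**Theorem 4.** *For infinitely many $v$ there are strongly regular graphs on $v$ vertices with WL dimension $\Omega(\log v)$.*

The constants have not been optimised.

### Method

Andréka, Givant and Németi [2] construct nonrepresentable relation algebras by keeping a system of groups fixed and *shifting* a product by a coset. Subgroups in general position make the shift compatible with the local axioms. However, there is no global choice of representatives, or *scaffold*, that removes it.

We apply this idea to the multiplication of a single group, which we shift by central elements. Our scaffolds are linear maps that remove the shift on a subgroup. They exist and can be extended on all the subgroups that arise in the game, while counting shows that they usually do not exist globally. A global scaffold has $\Theta(\log^2N)$ unknown coordinates, and one pebble exposes only $O(\log N)$ of them.

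General position is supplied by a random bilinear map, a form of lossless dimension expander (compare [10]). The bookkeeping uses a predimension in the style of Hrushovski [12]. Hiding a global twist from a pebble game goes back to [5]. The proof of Theorem 1, in §§2–6, is self-contained.

## 2. An expanding bilinear map

Fix $p$ and $k\ge2$. All vector spaces are over $\mathbb F=\mathbb F_p$. Put
$$d=100,\qquad L=25k,\qquad n=dL,$$
so that $\ell=12n+d$. Let $R,P,Q$ be vector spaces of dimensions $d,n,5n$ respectively.

**Lemma 5.** *There is a surjective linear map $\beta:R\otimes P\to Q$ such that every subspace $T\le P$ with $\dim T\le L$ satisfies*
$$\dim\bigl(\ker\beta\cap(R\otimes T)\bigr)\le\tfrac14\dim T.\tag{1}$$

*Proof.* Choose $\beta$ uniformly at random. Let $1\le s\le L$ and $t=\lfloor s/4\rfloor+1$, so that $s\le4t-1$. If (1) fails in dimension $s$, then $\beta$ vanishes on a $t$-dimensional subspace $K\le R\otimes T$ for some $s$-dimensional $T$.

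There are at most $p^{ns}$ choices of $T$. For each, there are at most $p^{dst}\le p^{nt}$ choices of $K$. The probability that $\beta(K)=0$ is $p^{-5nt}$. So (1) fails in dimension $s$ with probability at most $p^{n(s-4t)}\le p^{-n}$.

If $\beta$ is not surjective, some nonzero functional on $Q$ kills its image. This has probability at most $p^{5n-dn}\le p^{-n}$. The total failure probability is at most $(L+1)p^{-n}<1$. ∎

Fix such a $\beta$. The case $\dim T=1$ of (1) gives
$$\beta(r\otimes v)\ne0\quad\text{whenever }r\ne0\text{ and }v\ne0.\tag{2}$$

## 3. Shifted groups and scaffolds

By a *module* we mean a vector space $V$ with a bilinear map $R\times V\to V$, written $(r,x)\mapsto rx$, such that $r(r'x)=0$ for all $r,r',x$. The additive group of $R$ then acts on $V$ by $x\mapsto x+rx$.

We use two modules.

* $M=P\oplus Q$, where $r(v+w)=\beta(r\otimes v)\in Q$ for $v\in P$ and $w\in Q$.
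* $A=Q^*\oplus P^*$, where $r(\xi+\eta)\in P^*$ is the functional $v\mapsto\xi(\beta(r\otimes v))$, for $\xi\in Q^*$ and $\eta\in P^*$.

Let $\pi:M\to P$ be the projection with kernel $Q$.

A *shift* is a bilinear map $c:R\times P\to P^*$. There are $p^{dn^2}$ shifts. For $m\in M$, write $c(r,m)$ for $c(r,\pi m)$. Let $E_c$ be the space $A\oplus M$ with
$$r(a,m)=(ra+c(r,m),\ rm).$$
Every $r$ maps $E_c$ into $P^*\oplus Q$ and kills $P^*\oplus Q$. So $E_c$ is a module.

Define $G_c=E_c\rtimes R$. Explicitly, $G_c$ is the set $A\times M\times R$ with the product
$$(a,m,r)(a',m',r')=\bigl(a+a'+ra'+c(r,m'),\ \ m+m'+rm',\ \ r+r'\bigr).\tag{3}$$

The group $G_c$ has order $p^\ell$, and $E_c$ is an elementary abelian normal subgroup of index $p^d$. The subgroup $P^*\times Q\times0$ is central and has abelian quotient. For $r\in R$ and $v\in P$, with the convention $[x,y]=xyx^{-1}y^{-1}$, formula (3) gives
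$$[(0,0,r),(0,v,0)]=\bigl(c(r,v),\ \beta(r\otimes v),\ 0\bigr).\tag{4}$$
Thus $G_c$ has class exactly 2. For $e\in E_c$ we have $(e,r)^j=\bigl(je+\binom j2re,\ jr\bigr)$. So the exponent is $p$ for odd $p$, and 4 for $p=2$.

Until the end of §5, fix two shifts $c,c'$ and put $\varepsilon=c'-c$.

**Definition.** A *scaffold* on a submodule $U\le M$ is a linear map $X:U\to A$ such that
$$X(ru)=rX(u)+\varepsilon(r,u)\qquad(r\in R,\ u\in U).\tag{5}$$

We record three properties.

**(S1)** A scaffold restricts to a scaffold on any submodule. Scaffolds on $U$ and $V$ that agree on $U\cap V$ have a common extension to a scaffold on $U+V$. This holds because (5) is linear in $u$.

**(S2)** A scaffold maps $U\cap Q$ into $P^*$. Indeed, for $w\in U\cap Q$, equation (5) gives $rX(w)=0$ for all $r$. So the $Q^*$-component of $X(w)$ vanishes on the image of $\beta$, which is $Q$.

**(S3)** The set $A\times U\times R$ is a subgroup of both $G_c$ and $G_{c'}$. A scaffold $X$ on $U$ gives an isomorphism from the first subgroup to the second:
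$$\varphi_X(a,u,r)=(a+X(u),u,r).$$
This map is clearly bijective. For $g=(a,u,r)$ and $g'=(a',u',r')$, the elements $\varphi_X(gg')$ and $\varphi_X(g)\varphi_X(g')$ have the same last two coordinates. By (3), their first coordinates differ by
$$c(r,u')+X(ru')-rX(u')-c'(r,u'),$$
which is zero by (5).

## 4. Extending scaffolds

For a submodule $U\le M$, put
$$h(U)=\dim\pi U,\qquad\delta(U)=\dim(U\cap Q)-\bigl(d-\tfrac13\bigr)h(U).$$
Call $U$ *small* if $h(U)\le L$. For $j\ge0$, call $U$ *$j$-closed* if it is small and $\delta(V)\ge\delta(U)-j$ for every small submodule $V\supseteq U$. *Closed* means 0-closed. The submodule generated by $m\in M$ is $\langle m\rangle=\mathbb Fm+Rm$.

**Lemma 6.**

(a) *If $U$ is small, then $\delta(U)\ge h(U)/12$. In particular, $0$ is closed.*

(b) *For all $U$ and $m$, we have $h(U+\langle m\rangle)\le h(U)+1$ and $\delta(U+\langle m\rangle)\le\delta(U)+1$.*

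(c) *Any set of at most $k$ elements of $M$ lies in a closed submodule $U$ with $h(U)\le12k$.*

(d) *Let $U$ be $j$-closed. Let $S\le M$ be a subspace with $S\cap(U+Q)=0$ and $h(U)+\dim S\le L$. Then the kernel of*
$$R\otimes S\to Q/(U\cap Q),\qquad r\otimes s\mapsto rs+(U\cap Q),$$
*has dimension at most $\frac13\dim S+j$.*

*Proof.* (a) The space $U\cap Q$ contains $\beta(R\otimes\pi U)$. By (1), the latter has dimension at least $(d-\frac14)h(U)$.

(b) Note that $\dim(U\cap Q)=\dim U-h(U)$. Suppose first that $\pi m\in\pi U$. Then $Rm\subseteq U$, so adding $\langle m\rangle$ leaves $h$ unchanged and raises the dimension by at most 1.

Otherwise $h$ rises by 1 and the dimension by at most $d+1$. The intersection with $Q$ then gains at most $d$ dimensions, so $\delta$ rises by at most $\frac13$.

(c) By (b), the elements generate a small submodule with $\delta\le k$. Among the small submodules containing them, choose $U$ with $\delta(U)$ least. Then $U$ is closed, and (a) gives $h(U)\le12\delta(U)\le12k$.

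(d) Let $\rho$ be the dimension of the kernel, and let $RS$ be the span of all products $rs$. The submodule $V=U+S+RS$ has $h(V)=h(U)+\dim S$, so it is small. Since $S\cap(U+Q)=0$, we have $V\cap Q=(U\cap Q)+RS$. Therefore
$$-j\le\delta(V)-\delta(U)=(d\dim S-\rho)-\bigl(d-\tfrac13\bigr)\dim S=\tfrac13\dim S-\rho.\qquad∎$$

The next lemma is the main step.

**Lemma 7.** *Let $U$ be 2-closed, and let $V\supseteq U$ be a small submodule. Every scaffold $X$ on $U$ extends to a scaffold on $V$.*

*Proof.* Choose subspaces $W$ and $S$ with
$$V\cap Q=(U\cap Q)\oplus W,\qquad V=U\oplus W\oplus S.$$
Since $U\oplus W=V\cap(U+Q)$, we have $S\cap(U+Q)=0$ and $h(U)+\dim S=h(V)\le L$. For $r\in R$ and $s\in S$, write
$$rs=b_0(r\otimes s)+b(r\otimes s),$$
where $b_0:R\otimes S\to U\cap Q$ and $b:R\otimes S\to W$ are linear.

We look for an extension of the form
$$u+w+s\mapsto X(u)+z(w)+x(s),\qquad z\in\operatorname{Hom}(W,P^*),\quad x\in\operatorname{Hom}(S,Q^*).$$
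Such a map satisfies (5) on $U$. It also satisfies (5) on $W$, where every term vanishes. On $S$, equation (5) reads
$$z(b(r\otimes s))-rx(s)=\varepsilon(r,s)-X(b_0(r\otimes s)).$$
By (S2), the right side is a bilinear map $R\times S\to P^*$, that is, an element of $(R\otimes S\otimes P)^*$. It therefore suffices to show that the linear map
$$\Phi:\operatorname{Hom}(W,P^*)\oplus\operatorname{Hom}(S,Q^*)\to(R\otimes S\otimes P)^*,$$
$$\Phi(z,x)(r\otimes s\otimes v)=z(b(r\otimes s))(v)-x(s)(\beta(r\otimes v)),$$
is surjective.

Suppose it is not. Then some nonzero $Y\in R\otimes S\otimes P$ is killed by every $\Phi(z,x)$. The maps $z$ give all functionals on $W\otimes P$, and the maps $x$ give all functionals on $S\otimes Q$. Taking $x=0$, and then $z=0$, shows that $Y$ lies in the kernels of both maps
$$r\otimes s\otimes v\mapsto b(r\otimes s)\otimes v,\qquad r\otimes s\otimes v\mapsto s\otimes\beta(r\otimes v).\tag{6}$$

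Write $Y$ with the fewest possible terms in each of the following two ways, reordering the tensor factors in the second:
$$Y=\sum_{j=1}^{t}y_j\otimes v_j\quad(y_j\in R\otimes S,\ v_j\in P),\qquad Y=\sum_{i=1}^{\sigma}s_i\otimes y_i'\quad(s_i\in S,\ y_i'\in R\otimes P).$$
Then $t,\sigma\ge1$, and each of the four families $(y_j)$, $(v_j)$, $(s_i)$, $(y'_i)$ is linearly independent. Let $S'$ be the span of the $s_i$, and let $T$ be the span of the $v_j$. Contracting $Y$ with functionals dual to the $v_j$ shows that $y_j\in R\otimes S'$. Likewise $y_i'\in R\otimes T$.

The first map in (6) kills $Y$, so $b(y_j)=0$ for all $j$. This says that each $y_j$ lies in the kernel of $R\otimes S'\to Q/(U\cap Q)$. Lemma 6(d) gives
$$t\le\sigma/3+2\le L/3+2\le L.$$
The second map in (6) kills $Y$, so $\beta(y_i')=0$ for all $i$. Since $\dim T=t\le L$, inequality (1) gives
$$\sigma\le t/4\le\sigma/12+1/2.$$
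This is impossible for $\sigma\ge1$. ∎

Spoiler chooses two elements after seeing Duplicator's bijection. She therefore needs one function on $M$ that agrees with a scaffold on every pair of points. This function need not be linear.

**Lemma 8.** *Let $U$ be closed with $h(U)\le L-2$, and let $X$ be a scaffold on $U$. There is a function $\theta:M\to A$ extending $X$ with the following property. For all $m,m'\in M$, some scaffold on $U+\langle m\rangle+\langle m'\rangle$ extends $X$ and agrees with $\theta$ at $m$ and $m'$.*

*Proof.* Choose $m_1,m_2,\dots\in M$ representing the distinct one-dimensional subspaces of $M/(U+Q)$. For $i\ne j$, apply Lemma 6(d) to $S=\mathbb Fm_i+\mathbb Fm_j$. The kernel has dimension at most $2/3$, so it is zero. Thus each map $r\mapsto rm_i$ is injective, and each sum $U+Rm_i+Rm_j$ with $i\neq j$ is direct.

Put $B_i=U\oplus Rm_i$. Then $B_i\cap B_j=U$ for $i\ne j$. Define
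$$X_i(u+rm_i)=X(u)+\varepsilon(r,m_i).$$
This is a scaffold on $B_i$, because every term of (5) vanishes on $Rm_i$.

Let $\mathcal C$ be the set of submodules of the form $U+\langle m\rangle$ with $m\in M$. For each $V\in\mathcal C$ we define a scaffold $X_V$ on $V$ extending $X$.

*Type 0: $V\subseteq U+Q$.* Here $V=U+\mathbb Fw$ for some $w\in Q$.

* If $V\subseteq B_i$ for some $i$, put $X_V=X_i|_V$. This is unambiguous, since $i$ is unique unless $V=U$.
* Otherwise fix such a $w$, which is not in $U$, and put $X_V(u+\lambda w)=X(u)$. Every term of (5) vanishes at $w$.

*Type $i\ge1$: the image of $V$ in $M/(U+Q)$ is spanned by $m_i$.* Here $V=B_i\oplus\mathbb Fm_V$ for some $m_V\in m_i+Q$, and $V\cap(U+Q)=B_i$. Fix such an $m_V$. Let $X_V$ equal $X_i$ on $B_i$, and put $X_V(m_V)=0$. Equation (5) holds at $m_V$, because
$$X_V(rm_V)=X_i(rm_i)=\varepsilon(r,m_i)=\varepsilon(r,m_V).$$

We claim that $X_V$ and $X_{V'}$ agree on $V\cap V'$ for distinct $V,V'\in\mathcal C$. There are four cases.

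* If both have type 0, their intersection is $U$.
* If $V$ has type 0 and $V'$ has type $i\ge1$, their intersection is $V\cap B_i$. Either this is $U$, or $V\subseteq B_i$ and both maps agree with $X_i$ on $V$.
* If both have type $i\ge1$, each contains $B_i$ with codimension 1. Their intersection is $B_i$, where both maps equal $X_i$.
* If they have distinct types $i,j\ge1$, their intersection lies in $U+Q$. It therefore equals $B_i\cap B_j=U$.

This proves the claim. Define $\theta(m)=X_{U+\langle m\rangle}(m)$. Given $m$ and $m'$, use (S1) to combine the scaffolds on $U+\langle m\rangle$ and $U+\langle m'\rangle$. ∎

## 5. Duplicator's strategy

**Proposition 9.** *$G_c\equiv_kG_{c'}$ for all shifts $c,c'$.*

*Proof.* Duplicator maintains the following invariant.

> There are a closed submodule $U$ with $h(U)\le12k$ and a scaffold $X$ on $U$ such that every current pair lies on the graph of $\varphi_X$.

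Initially she takes $U=0$.

Suppose the invariant holds. Since $12k\le L-2$, Lemma 8 supplies a function $\theta$. Duplicator plays
$$f(a,m,r)=(a+\theta(m),m,r).$$
This is a bijection, and it extends $\varphi_X$.

Spoiler chooses two elements, with middle coordinates $m$ and $m'$. Put $U^+=U+\langle m\rangle+\langle m'\rangle$. By Lemma 8, there is a scaffold $X^+$ on $U^+$ such that all old and new pairs lie on the graph of $\varphi_{X^+}$. By (S3), this map is an isomorphism between subgroups. So Spoiler does not win in this round.

It remains to restore the invariant after Spoiler's deletions. By Lemma 6(b),
$$h(U^+)\le12k+2,\qquad\delta(U^+)\le\delta(U)+2.$$
Since $U$ is closed, every small $V\supseteq U^+$ satisfies $\delta(V)\ge\delta(U)\ge\delta(U^+)-2$. So $U^+$ is 2-closed.

By Lemma 6(c), the middle coordinates of the remaining pairs lie in a closed submodule $U'$ with $h(U')\le12k$. The submodule $U^++U'$ is small, because
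$$h(U^++U')\le24k+2\le L.$$
Extend $X^+$ to $U^++U'$ by Lemma 7, and restrict the result to $U'$. This scaffold on $U'$ satisfies the invariant. ∎

## 6. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* By §3 and Proposition 9, it remains to count the isomorphism types among the groups $G_c$.

Consider the subgroups
$$P^*\times Q\times0,\qquad0\times P\times0,\qquad0\times0\times R.$$
In every $G_c$, multiplication within each of them is vector addition. Fix a basis of each. Let $\Sigma$ be the union of these bases, so that $|\Sigma|=7n+d$.

Fix a group $G$ of order $p^\ell$. For each $c$ with $G_c\cong G$, choose an isomorphism $\psi_c:G_c\to G$. Suppose that $\psi_c$ and $\psi_{c'}$ agree on $\Sigma$. Then the isomorphism $\psi_{c'}^{-1}\psi_c:G_c\to G_{c'}$ fixes the three subgroups pointwise. Applying it to (4) gives $c=c'$.

So $c$ is determined by $\psi_c|_\Sigma$, and at most $p^{\ell(7n+d)}$ shifts give a group isomorphic to $G$. Since $d\le n/50$, we have
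$$\ell(7n+d)<85n^2,\qquad\ell^2<150n^2.$$
There are $p^{100n^2}$ shifts. Hence there are at least $p^{15n^2}\ge p^{\ell^2/10}$ isomorphism types. ∎

We will use one simple observation. For every finite group $K$,
$$G\equiv_kH\ \Longrightarrow\ G\times K\equiv_kH\times K.\tag{7}$$
Duplicator follows her strategy on the first coordinates and plays $f\times\mathrm{id}_K$. If the first coordinates of the position extend to an isomorphism $\varphi$ of subgroups, the whole position extends to $\varphi\times\mathrm{id}_K$.

*Proof of Theorem 2.* Write $\mu=\mu(N)$.

Guralnick [9] and Lucchini [13] proved that a finite group whose Sylow subgroups are all $j$-generated is $(j+1)$-generated. So every group of order $N$ has a generating $(\mu+1)$-tuple. A group of order $N$ containing a tuple of the same initial colour is isomorphic to it. Thus $D(N)\le\mu+1$.

The lower bound is trivial for $\mu\le100000$, since $D(N)\ge2$. Otherwise put $k=\lfloor(\mu-100)/30000\rfloor$. Then $k\ge3$ and $k\ge\mu/50000$. Choose a prime $p$ with $p^\mu\mid N$. Theorem 1 gives non-isomorphic groups $G\equiv_kH$ of order $p^\ell$, and $p^\ell$ divides $N$.

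Let $K$ be cyclic of order $N/p^\ell$. By the Krull–Remak–Schmidt theorem, finite groups cancel in direct products, so $G\times K\not\cong H\times K$. By (7), $(k-1)$-WL does not distinguish these groups. Hence $D(N)\ge k$.

The last assertion follows by considering powers of 2 and using $\mu(N)\le\log_2N$. ∎

## 7. Fixed-point logic with counting

*Proof of Theorem 3.* For a finite group $G$, let $E(G)$ be the set of elements $x$ that satisfy $x^2=1$ and have at most $2^{100}$ conjugates. If $E(G)$ is a subgroup, it is elementary abelian and normal. In that case, let $e(G)$ be the $\mathbb F_2$-dimension of the space of endomorphisms of $E(G)$ that commute with conjugation by $G$.

Let $\mathcal K$ be the class of groups $G$ such that $E(G)$ is a subgroup and the odd part of $|G|$ equals $2e(G)+1$. This class is closed under isomorphism. Membership is decidable in polynomial time: list $E(G)$, test whether it is a subgroup, choose a basis, and compute $e(G)$ by Gaussian elimination.

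Fix $k\ge2$ and carry out the construction with $p=2$. Let $K$ be cyclic of odd order. We claim that $E(G_c\times K)=E_c$.

Every element of $E_c$ has square 1 and is centralised by $E_c\times K$, which has index $2^{100}$. Conversely, every element of square 1 lies in $G_c$. An element of $G_c\setminus E_c$ acts on $E_c$ by $x\mapsto x+rx$ for some $r\ne0$. By (2), its centraliser in $E_c$ has index at least $2^n>2^{100}$ in $E_c$, so it has too many conjugates. This proves the claim.

Write $\hom(V,V')$ for the dimension of the space of module homomorphisms $V\to V'$. The claim gives $e(G_c\times K)=\hom(E_c,E_c)$.

By the count in §6, we can choose $c$ with $G_c\not\cong G_0$, where $0$ is the zero shift. The exact sequence of modules
$$0\to A\to E_c\to M\to0$$
does not split, since otherwise $E_c\cong A\oplus M=E_0$ and $G_c\cong G_0$. Left exactness of Hom gives
$$\begin{aligned}
\hom(E_c,E_c)&\le\hom(E_c,A)+\hom(E_c,M),\\
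\hom(E_c,M)&\le\hom(M,M)+\hom(A,M),\\
\hom(E_c,A)&<\hom(M,A)+\hom(A,A).
\end{aligned}$$
The last inequality is strict because $\mathrm{id}_A$ does not extend to $E_c$. Combining the three gives $\hom(E_c,E_c)<\hom(E_0,E_0)$.

Now take $|K|=2\hom(E_0,E_0)+1$. Then $G_0\times K\in\mathcal K$ and $G_c\times K\notin\mathcal K$. Yet these groups are $\equiv_k$-equivalent, by Proposition 9 and (7).

On finite structures, every sentence of fixed-point logic with counting is equivalent to a sentence of $k$-variable infinitary counting logic for some $k$ [15]. So no such sentence defines $\mathcal K$. ∎

## 8. Strongly regular graphs

*Proof of Theorem 4.* Let $G$ have order $N\ge5$. Its Latin square graph $\Gamma(G)$ has as vertices the triples $(x,y,z)\in G^3$ with $xyz=1$. Two distinct triples are adjacent when they agree in some coordinate. This graph is strongly regular with parameters $(N^2,3(N-1),N,6)$.

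It is classical that $\Gamma(G)\cong\Gamma(H)$ implies $G\cong H$ (see [1, 14]). We recall the argument. Call the set of vertices with a prescribed value in one coordinate a *line*. Each vertex lies on three lines, and a vertex outside a line has exactly two neighbours on it. So a clique not contained in a line meets every line in at most two vertices, and has at most four vertices. The lines are therefore exactly the cliques of size $N$. Thus an isomorphism preserves lines and permutes their three parallel classes.

The automorphisms $(x,y,z)\mapsto(y,z,x)$ and $(x,y,z)\mapsto(y^{-1},x^{-1},z^{-1})$ generate all permutations of the three classes. We may therefore assume that each class is preserved. This gives bijections $\alpha_1,\alpha_2,\alpha_3:G\to H$ with $\alpha_1(x)\alpha_2(y)=\alpha_3(xy)$. Substituting $x=1$ and $y=1$ in turn shows that $x\mapsto\alpha_1(1)^{-1}\alpha_1(x)$ is an isomorphism.

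Now apply Theorem 1 with $p=2$ and $k=2j$ to obtain non-isomorphic groups $G\equiv_{2j}H$. Identify each vertex with its first two coordinates. In the bijective $j$-pebble game on $\Gamma(G)$ and $\Gamma(H)$, Duplicator plays $f\times f$, where $f$ is her bijection in the group game. Pebbling a vertex amounts to choosing two group elements. The resulting isomorphism of subgroups preserves equality and adjacency of the pebbled vertices, so she wins.

Hence $(j-1)$-WL does not distinguish the non-isomorphic graphs $\Gamma(G)$ and $\Gamma(H)$ [5, 11]. They have $v=2^{120000j+200}$ vertices, so their WL dimension is $\Omega(\log v)$. ∎
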